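\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{ex}{Example}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\curl}{curl}

\title{The sharp waist inequality for three-manifolds\\ with a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the sharp waist inequality for closed three-manifolds $M$ with $\Ric\geq2$: for a generic map from $M$ to the plane, the supremum of the lengths of the fibers is at least $\mathrm{vol}(M)/\pi$. Equality forces $M$ to be the round sphere. The proof combines two sharp estimates for the area spanned by a fiber, one of which holds in every dimension.
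\end{abstract}

\section{Introduction and statement of the main results}

The isoperimetric inequality on the unit sphere $S^n$ has two classical extensions. The first one changes the space. Let $M$ be a closed connected $n$-manifold with $\Ric\geq n-1$, and write $|\cdot|$ for the volume of a submanifold in its own dimension. By the L\'evy--Gromov inequality \cite{GrLevy}, a hypersurface $\Sigma$ that divides $M$ into halves of equal volume satisfies
\begin{align*}
\frac{|\Sigma|}{|M|}\geq\frac{|S^{n-1}|}{|S^n|}.
\end{align*}
The second one changes the codimension. By the waist theorem of Almgren and Gromov \cite{Alm,GrFill,GrWaist}, a sufficiently regular map $f\colon S^n\to\R^k$ satisfies
\begin{align*}
\sup_y|f^{-1}(y)|\geq|S^{n-k}|.
\end{align*}
This raises the problem of whether the two can be combined: does $\Ric\geq n-1$ imply
\begin{align}\label{eq:problem}
\sup_y\frac{|f^{-1}(y)|}{|M|}\geq\frac{|S^{n-k}|}{|S^n|}
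\end{align}
for maps $f\colon M\to\R^k$ with $1<k<n$? The two classical proofs of the waist theorem use more than Ricci curvature. Gromov's proof cuts the sphere into convex pieces. Almgren's proof needs a lower bound for the volume of a minimal submanifold, and in higher codimension the tube comparison of Heintze and Karcher \cite{HK} involves sectional curvatures.

We settle the first case, $n=3$ and $k=2$. Let $m$ be the normalized volume measure of $M$. We call a smooth map $f\colon M\to\R^2$ \emph{nondegenerate} if there are $C<\infty$ and $\beta>1$ with
\begin{align}\label{eq:nondeg}
m(\{|f-y|<r\})\leq Cr^\beta\qquad\text{for all }y\in\R^2,\ r>0.
\end{align}
An open and dense set of smooth maps has this property, see Section \ref{sec:prelim}. We put $\Sigma_y=f^{-1}(y)$. From now on, all suprema over $y$ are taken over regular values.

\begin{thm}\label{thm:waist}
Let $M$ be a closed connected Riemannian three-manifold with $\Ric\geq2$, and let $f\colon M\to\R^2$ be nondegenerate. Then
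\begin{align*}
\sup_y|\Sigma_y|\geq\frac{|S^1|}{|S^3|}\,|M|=\frac{|M|}{\pi}.
\end{align*}
The inequality is strict unless $M$ is isometric to $S^3$.
\end{thm}

The proof passes through an intermediate quantity, the least area $\Fill(\Sigma)$ of a chain with boundary $\Sigma$. We bound it sharply from both sides. The upper bound is an isoperimetric inequality for curves. Note that $M$ as above is orientable, since its first Betti number and its Euler characteristic vanish.

\begin{thm}\label{thm:upper}
Let $M$ be a closed connected Riemannian three-manifold with $\Ric\geq2$. Then every smooth divergence-free vector field $X$ is the curl of a smooth vector field $Y$ with
\begin{align}\label{eq:curl}
\int_M|Y|\leq\int_M|X|.
\end{align}
Moreover, every smooth oriented link $\Sigma\subset M$ that is null-homologous over $\mathbb Z$ satisfies
\begin{align}\label{eq:fill}
\Fill(\Sigma)\leq|\Sigma|.
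\end{align}
\end{thm}

The lower bound holds in all dimensions. It compares the filling of a fiber with half of an equator.

\begin{thm}\label{thm:lower}
Let $M$ be a closed connected oriented Riemannian $n$-manifold, $n\geq2$, with $\Ric\geq n-1$, and let $f\colon M\to\R^2$ be nondegenerate. Then
\begin{align*}
\sup_y\frac{\Fill(\Sigma_y)}{|M|}\geq\frac{|S^{n-1}|}{2|S^n|}.
\end{align*}
The inequality is strict unless $M$ is isometric to $S^n$.
\end{thm}

Both bounds come from $L^1$-estimates for heat flows. For Theorem \ref{thm:upper} we run two heat flows of vector fields at once, twisted in opposite directions, and apply Bochner's formula to a convex function of the pair. For Theorem \ref{thm:lower} we find a fiber whose almost minimal fillings cut $M$ into two or three pieces, none with much more than half of the volume. We then use a gradient estimate for the heat flow of this partition.

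The following examples show the scope of the results.

\begin{ex}\label{ex:sphere}
Round spheres: Let $f(x)=(x_1,x_2)$ on $S^n$. Then \eqref{eq:nondeg} holds with $\beta=3/2$. Each fiber has volume at most $|S^{n-2}|$. It bounds the preimage of a ray pointing away from the origin, which is at most half of an equator. So Theorems \ref{thm:waist} and \ref{thm:lower} are sharp. Since Theorem \ref{thm:waist} is deduced from the other two, the constants in \eqref{eq:curl} and \eqref{eq:fill} are sharp as well.
\end{ex}

\begin{ex}
Berger spheres: Multiply the length of the Hopf fibers of $S^3$ by $t$, where $4/3<t^2<2$. The smallest Ricci curvature is $4-2t^2>0$ and the smallest sectional curvature is $4-3t^2<0$. After rescaling to $\Ric\geq2$, the latter tends to $-\infty$ as $t^2\to2$. Our assumption thus gives no lower bound for sectional curvature.
\end{ex}

\begin{ex}
Products: The manifold $S^2(1/\sqrt3)\times S^2(1/\sqrt3)$ has $\Ric=3$. Let $\Sigma$ be the product of two oppositely oriented antipodal points with the second factor. Then $\Fill(\Sigma)/|\Sigma|=\pi/(2\sqrt3)$, which exceeds the value $\pi/4$ of a great two-sphere in $S^4$. So the sharp analogue of \eqref{eq:fill} fails in dimension four. We do not prove \eqref{eq:problem} for any $n\geq4$.
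\end{ex}

We add some comments on earlier work.

A detailed account of Gromov's proof is given by Memarian \cite{Mem1}, who also obtained waist bounds under positive sectional curvature \cite{Mem2}. Klartag \cite{Kla} and Akopyan, Hubard and Karasev \cite{AHK} derive waist inequalities for other spaces, in part by transporting the known ones with Lipschitz maps. Measure-preserving contractions from the round sphere exist for two-spheres of curvature at least one \cite{AHZ}, but need not exist under $\Ric\geq n-1$ in higher dimensions \cite{Ary}. Passing from filling inequalities to waist inequalities is an idea of Gromov \cite{GrFill}, used in codimension two by Bader and Sauer \cite{BS}. Those arguments do not give sharp constants. To our knowledge, no sharp waist inequality with $1<k<n$ was known under a Ricci bound alone.

The $L^2$-counterpart of \eqref{eq:curl} is the known fact that the nonzero eigenvalues of $\curl$ have modulus at least $2$, see B\"ar \cite{Bar}. On $S^3$ our two heat flows belong to the left- and right-invariant trivializations of the tangent bundle. Explicit inverses of $\curl$ on $S^3$ are due to DeTurck and Gluck \cite{DG}.

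The partition inequality in Proposition \ref{prop:partition} is a version, with unequal weights and a curvature bound, of the Gaussian double bubble theorem of Milman and Neeman \cite{MN}. L\'evy--Gromov inequalities for clusters appear in \cite{LGC}. The idea of deducing a first-moment inequality from concavity in a Gram matrix is taken from Wang's work on the sphere \cite{Wang}, and the semigroup approach to isoperimetry is that of Bakry and Ledoux \cite{BL}. We prove the version that we need, without claiming the method as new. The use of a degree argument to find a map of mean zero is familiar from Ginzburg--Landau min-max theory \cite{Ste}.

\medskip
The paper is organized as follows. Section \ref{sec:prelim} describes fillings by circle-valued maps and recalls the heat flow on the Gaussian cone. Section \ref{sec:upper} proves Theorem \ref{thm:upper}. In Section \ref{sec:lower} we derive the gradient estimate and the partition inequality, and in Section \ref{sec:final} we prove Theorems \ref{thm:lower} and \ref{thm:waist}.

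\section{Preliminaries}\label{sec:prelim}

Throughout, $(M,g)$ is a closed connected oriented $n$-manifold with $n\geq2$ and $\Ric\geq n-1$. Integrals over $M$ without an indicated measure, and the norm $\|\cdot\|_1$, refer to the Riemannian volume. We identify $\R^2$ with $\mathbb C$, and vector fields with one-forms.

By Bochner's formula, $H^1(M;\R)=0$, and the Hodge heat semigroup $\vec P_s$ on one-forms is dominated pointwise by the heat semigroup on functions \cite{Bak}. In particular, $\vec P_s$ is strongly continuous on $L^1$. It maps a one-form with measure coefficients to a smooth one-form and does not increase its mass.

\subsubsection*{Fibers and their fillings}

For an open and dense set of smooth maps $f\colon M\to\R^2$, all singular points are folds or cusps \cite{Whi,Lev}. Near every point, such a map can be written in suitable coordinates as $(x_1,h(x))$, where $h$ is a monic polynomial of degree $1$, $2$ or $3$ in $x_2$. Fubini's theorem then gives \eqref{eq:nondeg} with $\beta=4/3$.

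For a null-homologous closed oriented submanifold $\Sigma$ of codimension two, $\Fill(\Sigma)$ is the infimum of the masses of real $(n-1)$-currents with boundary $\Sigma$. Given a smooth map $f\colon M\to\mathbb C$, we define on $M\setminus\Sigma_y$
\begin{align*}
u_y=\frac{f-y}{|f-y|},\qquad \alpha_y=d\arg(f-y).
\end{align*}
If $y$ is a regular value, then $\alpha_y\in L^1$. If $f$ is nondegenerate, the functions $|f-y|^{-1}$ are bounded in $L^p$ for $1<p<\beta$, uniformly in $y$. In that case $y\mapsto u_y$ and $y\mapsto\alpha_y$ are continuous from all of $\mathbb C$ to $L^1$.

Let $y$ be a regular value, $\varphi\in C^\infty(M)$ and $u=e^{i\varphi}u_y$. The map $e^{i\varphi}(f-y)$ is a submersion near $\Sigma_y$. Hence for each regular value $\zeta\in S^1$ of $u$, the \emph{page}
\begin{align*}
N_\zeta=u^{-1}(\zeta)\cup\Sigma_y
\end{align*}
is a compact oriented hypersurface with boundary $\Sigma_y$. By the coarea formula,
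\begin{align}\label{eq:coarea}
\int_{S^1}|N_\zeta|\,d\zeta=\|\alpha_y+d\varphi\|_1.
\end{align}
The next lemma is a standard consequence, cf.\ \cite{ABL}.

\begin{lma}\label{lem:fill}
For every regular value $y$,
\begin{align*}
2\pi\Fill(\Sigma_y)=\inf_{\varphi\in C^\infty(M)}\|\alpha_y+d\varphi\|_1.
\end{align*}
In particular, $\Fill(\Sigma_y)$ is also the infimum of the areas of smooth embedded oriented hypersurfaces with boundary $\Sigma_y$.
\end{lma}

\begin{proof}
The inequality ``$\leq$'' follows from \eqref{eq:coarea}. For the converse, regard $(n-1)$-currents of finite mass as one-forms with measure coefficients. Then $\alpha_y$ is the integral over $\zeta$ of the pages of $u_y$, so its boundary is $2\pi\Sigma_y$. If $\partial N=\Sigma_y$, then $2\pi N-\alpha_y$ is closed, and so $\vec P_s(2\pi N-\alpha_y)=d\varphi_s$ for a smooth function $\varphi_s$. Thus
\begin{align*}
\|\alpha_y+d\varphi_s\|_1\leq2\pi\,\mathrm{mass}(N)+\|\alpha_y-\vec P_s\alpha_y\|_1,
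\end{align*}
and we let $s\to0$. The last assertion follows from \eqref{eq:coarea}.
\end{proof}

\subsubsection*{The Gaussian cone}

Let $\mathcal C=(0,\infty)\times M$, with the metric $dr^2+r^2g$ and the probability measure $\mu$ proportional to $r^ne^{-r^2/2}\,dr\,dm$. The Ricci curvature of $\mathcal C$ is nonnegative and the Hessian of $r^2/2$ is the metric. So the Bakry--\'Emery tensor $\Ric_\mu$ of
\begin{align*}
\mathcal L=\Delta_{\mathcal C}-r\partial_r
\end{align*}
is at least $1$. The diffusion generated by $\mathcal L$ never leaves $\mathcal C$, because its radial part is the norm of an Ornstein--Uhlenbeck process in $\R^{n+1}$. We denote its semigroup by $P_t$.

A function or a set on $M$ will be identified with its pull-back to $\mathcal C$. The cone over a hypersurface $N\subset M$ has weighted area $s_n|N|/|M|$, where $s_n=\int r^{-1}d\mu$. Taking for $N$ an equator of $S^n$, we find
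\begin{align}\label{eq:sn}
s_n\frac{|S^{n-1}|}{|S^n|}=\frac1{\sqrt{2\pi}}.
\end{align}

The completion of $(\mathcal C,\mu)$ is an RCD$(1,\infty)$-space, by the cone theorem \cite{Ket} and the result on convex weights in \cite{AGS}. The vertex has capacity zero, so the heat flow of this space is $P_t$. We use two consequences.
\begin{enumerate}
\item[i)] For bounded Borel $h$ and $t>0$, we have $|\nabla P_th|\leq t^{-1/2}\|h\|_\infty$, see \cite{AGS}.
\item[ii)] Let $\U$ be the Gaussian isoperimetric function, so that $\U(v)$ is the standard normal density at the quantile of order $v$. For Lipschitz $h\colon\mathcal C\to[0,1]$,
\begin{align}\label{eq:bobkov}
\U(P_th)\leq P_t\sqrt{\U(h)^2+(1-e^{-2t})|\nabla h|^2}.
\end{align}
This is the local Bobkov inequality of \cite{BL}. Its extension to RCD-spaces \cite{AM} rests on the self-improvement of Bochner's inequality \cite{Sav}.
\end{enumerate}

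By separation of variables, the eigenvalues of $-\mathcal L$ are the numbers $\gamma+2j$, where $j\in\mathbb N_0$, $\gamma\geq0$, and $\gamma(\gamma+n-1)$ is an eigenvalue of $-\Delta_M$. The theorems of Lichnerowicz and Obata show that the spectral gap $\Lambda$ of $-\mathcal L$ satisfies
\begin{align}\label{eq:gap}
\Lambda\geq1,\qquad\text{and}\qquad\Lambda>1\ \text{ unless $M$ is isometric to $S^n$.}
\end{align}

\section{Heat flows of vector fields and filling estimates}\label{sec:upper}

In this section $n=3$, and $S=\Ric-2$ is a nonnegative endomorphism of $TM$. For an oriented orthonormal frame $(e_i)$ put $E_ia=e_i\times a$. Then
\begin{align*}
\curl X=\sum_iE_i\nabla_iX,\qquad\sum_iE_i^2=-2.
\end{align*}
The Hodge Laplacian on vector fields is $\Delta_H=\curl^2-\nabla\operatorname{div}=\nabla^*\nabla+\Ric$. For the metric connections $\nabla^\pm_i=\nabla_i\pm E_i$ we obtain the Bochner formulas
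\begin{align}\label{eq:bochner}
H_\pm:=\Delta_H\mp2\curl=(\nabla^\pm)^*\nabla^\pm+S.
\end{align}
The divergence-free fields in $L^2$ have an orthonormal basis of smooth eigenfields of $\curl$. The eigenvalues $c$ are nonzero because $H^1(M;\R)=0$. On such an eigenfield $H_\pm$ acts as $c^2\mp2c$. Since $H_\pm\geq0$, we have $|c|\geq2$.

\subsubsection*{A coupled $L^1$-estimate}

We need a sharp estimate for the difference of the two semigroups $e^{-tH_\pm}$. Put
\begin{align*}
\kappa(t)=\sum_{l=0}^\infty\Big(\frac1{2l+3}-\frac1{2l-1}\Big)e^{-4l(l+1)t}.
\end{align*}

\begin{Prop}\label{prop:coupled}
For every smooth vector field $X$ and every $t>0$,
\begin{align*}
\|e^{-tH_+}X-e^{-tH_-}X\|_1\leq\kappa(t)\|X\|_1.
\end{align*}
\end{Prop}

\begin{proof}
Let $(\nu_s)_{s\geq0}$ be the heat kernel measures on $SO(3)$ for the bi-invariant Laplacian defined by the basis $E_1,E_2,E_3$ of its Lie algebra. For $\eps>0$ and $w=(a,b)\in\R^3\times\R^3$ define
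\begin{align*}
\Phi_\tau(w)=\int_{SO(3)}\sqrt{\eps^2+|a-Rb|^2}\,d\nu_{4\tau}(R).
\end{align*}
This function is smooth and convex in $w$. It is invariant under simultaneous rotations of $a$ and $b$, since $\nu_s$ is invariant under conjugation. It is also even. Because $O(3)=\pm SO(3)$, it is invariant under the diagonal action of $O(3)$. In particular, it defines a function on $TM\oplus TM$.

We record two properties of $\Phi_\tau$. First, let $\Pi$ be the orthogonal projection onto a line, acting on both components of $w$. Then $1-2\Pi$ is a reflection, so by convexity
\begin{align*}
\Phi_\tau(w)=\Phi_\tau(w-2\Pi w)\geq\Phi_\tau(w)-2D\Phi_\tau(w)[\Pi w].
\end{align*}
As $S$ is a nonnegative combination of such projections, we get
\begin{align}\label{eq:sign}
D\Phi_\tau(w)[Sw]\geq0.
\end{align}
Second, put $K_iw=(E_ia,-E_ib)$. By invariance, $\Phi_\tau(e^{\theta K_i}w)=\Phi_\tau(a,e^{-2\theta E_i}b)$. Differentiating twice at $\theta=0$ and summing over $i$ gives
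\begin{align}\label{eq:bellman}
\sum_i\Big(D^2\Phi_\tau[K_iw,K_iw]+D\Phi_\tau[K_i^2w]\Big)=\partial_\tau\Phi_\tau.
\end{align}

Now let $w_s=(e^{-sH_+}X,e^{-sH_-}X)$. By \eqref{eq:bochner},
\begin{align*}
\partial_sw=-\nabla^*\nabla w+2\sum_iK_i\nabla_iw+\sum_iK_i^2w-Sw.
\end{align*}
Write $\Phi=\Phi_{t-s}$, with all derivatives evaluated at $w=w_s$. The vector field $\sum_iD\Phi[\nabla_iw+2K_iw]\,e_i$ does not depend on the frame. Since the cross product is parallel, its divergence is
\begin{align*}
D\Phi\Big[-\nabla^*\nabla w+2\sum_iK_i\nabla_iw\Big]+\sum_iD^2\Phi[\nabla_iw,\nabla_iw+2K_iw].
\end{align*}
The integral of this expression vanishes. Together with \eqref{eq:bellman}, this yields
\begin{align*}
\frac d{ds}\int_M\Phi_{t-s}(w_s)
=-\int_M\Big(\sum_iD^2\Phi[\nabla_iw+K_iw,\nabla_iw+K_iw]+D\Phi[Sw]\Big).
\end{align*}
The right-hand side is nonpositive, by convexity and \eqref{eq:sign}. We compare $s=t$ with $s=0$ and let $\eps\to0$. For any fixed unit vector $e\in\R^3$ we obtain
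\begin{align*}
\|e^{-tH_+}X-e^{-tH_-}X\|_1\leq\|X\|_1\int_{SO(3)}|e-Re|\,d\nu_{4t}(R).
\end{align*}

Under $\nu_{4t}$, the point $Re$ is distributed according to the heat kernel of $S^2$ at time $4t$. Hence the Legendre polynomial $\mathsf P_l(\langle e,Re\rangle)$ has mean $e^{-4l(l+1)t}$. The classical, uniformly convergent expansion
\begin{align*}
\sqrt{2-2x}=\sum_{l=0}^\infty\Big(\frac1{2l+3}-\frac1{2l-1}\Big)\mathsf P_l(x),\qquad-1\leq x\leq1,
\end{align*}
shows that the last integral equals $\kappa(t)$.
\end{proof}

\subsubsection*{Inverting the curl}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\curl^{-1}$ be the inverse of $\curl$ on divergence-free fields. It is bounded on $L^2$ and preserves smoothness. So it is enough to prove $\|\curl^{-1}X\|_1\leq\|X\|_1$ when $X$ is a finite sum of eigenfields.

For $|c|\geq1$ and $\tau>0$ we have
\begin{align*}
e^{-\tau|c-1|}-e^{-\tau|c+1|}=2\sinh(\tau)\operatorname{sgn}(c)\,e^{-\tau|c|}.
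\end{align*}
Since $1+H_\pm$ acts as $(c\mp1)^2$, it follows that
\begin{align}\label{eq:inverse}
\curl^{-1}X=\int_0^\infty\frac{e^{-\tau\sqrt{1+H_+}}X-e^{-\tau\sqrt{1+H_-}}X}{2\sinh\tau}\,d\tau.
\end{align}
By subordination, there is a probability measure $\eta_\tau$ on $(0,\infty)$ such that $e^{-\tau\sqrt z}=\int e^{-tz}\,d\eta_\tau(t)$ for all $z\geq0$. Proposition \ref{prop:coupled} therefore bounds the $L^1$-norm of the numerator in \eqref{eq:inverse} by $\|X\|_1$ times
\begin{align*}
\int e^{-t}\kappa(t)\,d\eta_\tau(t)
&=\sum_{l=0}^\infty\Big(\frac1{2l+3}-\frac1{2l-1}\Big)e^{-(2l+1)\tau}\\
&=2\sinh(2\tau)\operatorname{artanh}(e^{-\tau})-2\sinh\tau.
\end{align*}
Here we used $1+4l(l+1)=(2l+1)^2$. After division by $2\sinh\tau$, this becomes
\begin{align*}
2\cosh(\tau)\operatorname{artanh}(e^{-\tau})-1=\frac d{d\tau}\Big(2\sinh(\tau)\operatorname{artanh}(e^{-\tau})\Big).
\end{align*}
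The function in parentheses tends to $0$ as $\tau\to0$ and to $1$ as $\tau\to\infty$. This proves \eqref{eq:curl}.

Let $\Sigma$ be a null-homologous link. It is the transverse zero set of a section of a complex line bundle whose Euler class is dual to $[\Sigma]=0$. The bundle is thus trivial, and $\Sigma=f^{-1}(0)$ for a smooth map $f\colon M\to\mathbb C$ with regular value $0$. The curl of $\alpha_0$ is the vector measure of mass $2\pi|\Sigma|$ tangent to $\Sigma$. Since $\vec P_s$ commutes with $\curl$, the smooth divergence-free field $X_s=\curl\vec P_s\alpha_0$ satisfies $\|X_s\|_1\leq2\pi|\Sigma|$. The field $\curl^{-1}X_s-\vec P_s\alpha_0$ is curl-free, hence equal to some $d\varphi_s$. By the first part,
\begin{align*}
\|\alpha_0+d\varphi_s\|_1\leq2\pi|\Sigma|+\|\alpha_0-\vec P_s\alpha_0\|_1.
\end{align*}
Letting $s\to0$ and using Lemma \ref{lem:fill}, we obtain \eqref{eq:fill}.
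\end{proof}

\section{Lower bounds for the fillings of fibers}\label{sec:lower}

We return to arbitrary dimension $n\geq2$. The first two subsections bound from below the weighted area of two or three pages, in terms of the volumes between them.

\subsection{Gaussian moments and gradient estimates}

Let $k\in\{2,3\}$, and take indices modulo $k$. Let $v=(v_1,\dots,v_k)$ be a probability vector with positive entries. For points $p=(p_1,\dots,p_k)$ of a Euclidean space with standard Gaussian vector $G$, define
\begin{align*}
F(p,\lambda)=\E\max_i\big(\langle p_i,G\rangle-\lambda_i\big),\qquad
J(v,p)=\inf_{\lambda\in\R^k}\big(F(p,\lambda)+\langle\lambda,v\rangle\big).
\end{align*}
The value $J(v,p)$ is continuous in $p$ and depends on $p$ only through the distances $|p_i-p_j|$.

Let $\iota$ be a random index with law $v$, coupled with $G$ in any way. We call $Z_i=\E[G1_{\{\iota=i\}}]$ its \emph{moments}. They satisfy
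\begin{align}\label{eq:dual}
\sum_iZ_i=0,\qquad|Z_i|\leq\U(v_i),\qquad\sum_i\langle p_i,Z_i\rangle\leq J(v,p).
\end{align}
The second relation holds because half-spaces maximize the Gaussian first moment for a given measure.

Suppose that the $p_i$ are affinely independent. Then $F$ is smooth, and $F(p,\lambda)+\langle\lambda,v\rangle$ is coercive with positive definite Hessian in $\lambda$, modulo constant vectors. So $J$ is smooth. At the minimizing $\lambda$, the index that attains the maximum in $F$ has law $v$, and it gives equality in the last relation of \eqref{eq:dual}.

From now on we fix affinely independent points $q_1,\dots,q_k$ and write
\begin{align*}
J(v)=J(v,q),\qquad c_j=|q_{j+1}-q_j|.
\end{align*}
The preceding remarks, applied to an independent and to an optimal index, give
\begin{align}\label{eq:upperJ}
0\leq J(v)\leq\sum_i|q_i-q_j|\,\U(v_i)\qquad\text{for each }j.
\end{align}
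For vectors $Z_i$ with sum zero, $D^2J(v)[Z,Z]$ denotes the Hessian of $J$ on the simplex, applied to each coordinate of $Z$ and summed over the coordinates. The next lemma is a Gaussian counterpart of the first-moment inequality in \cite{Wang}.

\begin{lma}\label{lem:moment}
The moments of every random index with law $v$, in any dimension, satisfy
\beg{align*}
-D^2J(v)[Z,Z]\leq J(v).
\end{align*}
\end{lma}

\begin{proof}
If $k=2$, then $J(v)=c_1\U(v_1)$, and the claim follows from $\U\U''=-1$ and \eqref{eq:dual}. Let $k=3$.

\emph{Step 1: derivatives.} Consider a nondegenerate triangle $p$ in $\R^2$ and the minimizing $\lambda$. For the three oriented edges $e=(j,j+1)$, write $p_e=p_{j+1}-p_j$ and $d_e=|p_e|$. We use the same notation for other differences. The regions on which the three indices attain the maximum are separated by three rays $R_e$. These start at a common point $x_0$ and point along the outer unit normals $\tau_e$ of the triangle. In particular $\sum_ed_e\tau_e=0$.

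Let $\rho$ be the standard Gaussian density on $\R^2$, and put $L_e=d_e^{-1}\int_{R_e}\rho$. Let $L$ be the symmetric matrix with $\langle z,Lz\rangle=\sum_eL_ez_e^2$. Differentiating the maximum, and using the divergence theorem in the first formula, we get
\begin{align}
D_pF[\dot p]&=\sum_eL_e\langle p_e,\dot p_e\rangle,\label{eq:first}\\
D^2F[(\dot p,\dot\lambda),(\dot p,\dot\lambda)]&=\sum_e\frac1{d_e}\int_{R_e}\big(\langle\dot p_e,x\rangle-\dot\lambda_e\big)^2\rho.\label{eq:second}
\end{align}
Thus $D_\lambda^2F=L$. By Legendre duality and by homogeneity in $p$,
\begin{align}\label{eq:J}
D_v^2J(v,p)=-L^{-1},\qquad J(v,p)=\sum_eL_e|p_e|^2,
\end{align}
where $L$ is inverted on vectors with sum zero.

\emph{Step 2: for every $\dot p$ there is $\dot\lambda$ such that \eqref{eq:second} is at most $\sum_eL_e|\dot p_e|^2$.} Equip $R_e$ with the probability measure proportional to $\rho$. Then $\langle x,\tau_e\rangle$ is a standard normal variable conditioned to exceed $a_e=\langle x_0,\tau_e\rangle$. Let $h_e$ be its mean and put $m_e=h_e-a_e>0$. Integration by parts shows that its variance is $1-h_em_e$ and that $L_e=\rho(x_0)/(d_eh_e)$. Since $\sum_ed_ea_e=0$, we have
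\begin{align*}
\sum_ed_eh_e=\sum_ed_em_e=:D.
\end{align*}
The function $\ell_e(x)=\langle\dot p_e,x\rangle-\dot\lambda_e$ has slope $b_e=\langle\dot p_e,\tau_e\rangle$ along $R_e$, and $\sum_e\ell_e(x_0)=0$. So the means of the three functions $\ell_e$ add up to $B=\sum_eb_em_e$. Subject to this constraint, they can be prescribed freely by choosing $\dot\lambda$. We choose them to be $Bd_eh_e/D$. Then \eqref{eq:second} equals
\begin{align*}
\sum_eL_eb_e^2+\rho(x_0)\Big(\frac{B^2}D-\sum_e\frac{b_e^2m_e}{d_e}\Big).
\end{align*}
The bracket is nonpositive by the Cauchy--Schwarz inequality, and $|b_e|\leq|\dot p_e|$.

\emph{Step 3: concavity.} Let $p$ be any three points of a Euclidean space. For $0\leq t<1$ there is a smooth family of nondegenerate planar triangles $p(t)$ with
\begin{align*}
|p_e(t)|^2=(1-t)|q_e|^2+t|p_e|^2,
\end{align*}
because the Gram matrix of two edges stays positive definite. Along this family, $\langle p_e(t),\ddot p_e(t)\rangle=-|\dot p_e(t)|^2$.

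Put $j(t)=J(v,p(t))$. Fix $t_0$, let $\lambda$ be the minimizer at $t_0$, and take $\dot\lambda$ from Step 2. With $\lambda(t)=\lambda+(t-t_0)\dot\lambda$, the function $F(p(t),\lambda(t))+\langle\lambda(t),v\rangle$ touches $j$ from above at $t_0$. By \eqref{eq:first} and Step 2, its second derivative there is nonpositive. Hence $j$ is concave. Let $L$ now be the matrix belonging to $q$. Using \eqref{eq:first} and \eqref{eq:J}, we find
\begin{align*}
J(v,p)\leq j(0)+j'(0)=\frac12J(v)+\frac12\sum_eL_e|p_e|^2.
\end{align*}
Finally take $p=L^{-1}Z$. Then
\begin{align*}
Q:=-D^2J(v)[Z,Z]=\sum_i\langle p_i,Z_i\rangle=\sum_eL_e|p_e|^2.
\end{align*}
By \eqref{eq:dual}, $Q\leq J(v,p)\leq\frac12J(v)+\frac12Q$, as required.
\end{proof}

\begin{Prop}\label{prop:gradient}
Let $\Omega_1,\dots,\Omega_k$ be a Borel partition of $\mathcal C$, up to null sets, into sets of positive measure. Put $w_t=(P_t1_{\Omega_i})_{i=1}^k$. Then for all $t>0$,
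\begin{align*}
-D^2J(w_t)[\nabla w_t,\nabla w_t]\leq\frac{J(w_t)}{e^{2t}-1}.
\end{align*}
\end{Prop}

\begin{proof}
We use the Bismut--Elworthy--Li argument \cite{EL}. Fix $x\in\mathcal C$ and put $\sigma^2=e^{2t}-1$. Let $X_s$ be the $\mathcal L$-diffusion started at $x$, driven by a standard Brownian motion $B$ in $T_x\mathcal C$. We identify the tangent spaces along $X$ with $T_x\mathcal C$ by stochastic parallel transport. Let $Q_s$ solve $\dot Q_s=-Q_s\Ric_\mu(X_s)$ with $Q_0=1$. Then $\|Q_s\|\leq e^{-s}$.

For bounded Borel $h$, the process $Q_s\nabla P_{t-s}h(X_s)$, $s<t$, is a local martingale. By the gradient bound i) of Section \ref{sec:prelim}, it is a martingale. Moreover,
\begin{align*}
h(X_t)=P_th(x)+\sqrt2\int_0^t\langle\nabla P_{t-s}h(X_s),dB_s\rangle.
\end{align*}
With an independent Brownian motion $B'$, define
\begin{align*}
G=\frac{\sqrt2}\sigma\int_0^te^{2s}\Big(Q_s\,dB_s+(e^{-2s}-Q_sQ_s^*)^{1/2}\,dB'_s\Big).
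\end{align*}
This stochastic integral has deterministic quadratic variation, equal to the identity at time $t$. So $G$ is a standard Gaussian vector. It\^o's isometry gives
\begin{align*}
\E[h(X_t)G]=\frac2\sigma\int_0^te^{2s}\,\E[Q_s\nabla P_{t-s}h(X_s)]\,ds=\sigma\nabla P_th(x).
\end{align*}
Thus the index of the set containing $X_t$ has law $w_t(x)$ and moments $\sigma\nabla w_t(x)$. The entries of $w_t(x)$ are positive, so Lemma \ref{lem:moment} applies.
\end{proof}

\subsection{From gradient estimates to the areas of pages}

Let $y$ be a regular value of $f$, and let $u=e^{i\varphi}u_y$. Let $\zeta_1,\dots,\zeta_k$ be distinct regular values of $u$ in cyclic order. Let $\Omega_j$ be the preimage under $u$ of the open arc from $\zeta_{j-1}$ to $\zeta_j$. The page $N_{\zeta_j}$ separates $\Omega_j$ from $\Omega_{j+1}$.

\begin{Prop}\label{prop:partition}
Suppose that $v_j=m(\Omega_j)\geq\delta>0$ for all $j$. There is a constant $C$, depending only on $q$ and $\delta$, such that for all $t>0$
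\begin{align*}
\frac{s_n}{|M|}\sum_{j=1}^kc_j|N_{\zeta_j}|\geq\frac{J(v)-Ce^{-2\Lambda t}}{\sqrt{1-e^{-2t}}}.
\end{align*}
\end{Prop}

\begin{proof}
Let $w_t=(P_t1_{\Omega_i})_i$ on $\mathcal C$, and put $\psi_t=J(w_t)/\sqrt{1-e^{-2t}}$. By Proposition \ref{prop:gradient},
\begin{align*}
(\partial_t-\mathcal L)\psi_t\leq0.
\end{align*}
The function $\psi$ is smooth, and it is bounded for times away from zero. It\^o's formula gives $\psi_t\leq P_{t-s}\psi_s$ for $0<s<t$. Hence $\int\psi_t\,d\mu$ is nonincreasing in $t$.

We first bound this integral from below. Since $J$ is nonnegative and smooth, we have
\begin{align*}
J(z)\geq J(v)+DJ(v)[z-v]-C|z-v|^2
\end{align*}
for all $z$ in the open simplex, with $C=C(q,\delta)$. Also $\int w_t\,d\mu=v$ and $\int|w_t-v|^2d\mu\leq e^{-2\Lambda t}$. Therefore
\begin{align}\label{eq:large}
\int\psi_t\,d\mu\geq\frac{J(v)-Ce^{-2\Lambda t}}{\sqrt{1-e^{-2t}}}.
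\end{align}

Next we bound its limit as $t\to0$ from above. Let $\pi_i$ be the weighted area measure on the cone over $N_{\zeta_{i-1}}\cup N_{\zeta_i}$, that is, the perimeter measure of $\Omega_i$ in $(\mathcal C,\mu)$. There are Lipschitz functions $h_l\colon\mathcal C\to[0,1]$ such that $h_l\to1_{\Omega_i}$ in $L^1(\mu)$, and $|\nabla h_l|\,\mu\to\pi_i$ in duality with bounded continuous functions. Indeed, take smooth functions on $M$ that converge strictly in $BV$ to $1_{\Omega_i}$, and multiply the $l$-th one by $\min(lr,1)$.

Apply \eqref{eq:bobkov} to $h_l$ and integrate against a bounded Borel function $\chi\geq0$. Since $P_t$ is symmetric, and $P_t\chi$ is bounded and continuous, the limit $l\to\infty$ gives
\begin{align}\label{eq:local}
\int\chi\,\U(P_t1_{\Omega_i})\,d\mu\leq\sqrt{1-e^{-2t}}\int P_t\chi\,d\pi_i.
\end{align}
Choose a continuous partition of unity $(\theta_j)$ on $S^1$ with $\theta_j(\zeta_j)=1$, and put $\chi_j=\theta_j\circ u$. By \eqref{eq:upperJ} and \eqref{eq:local},
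\begin{align*}
\int\psi_t\,d\mu\leq\sum_{i,j}|q_i-q_j|\int P_t\chi_j\,d\pi_i.
\end{align*}
As $t\to0$, we have $P_t\chi_j\to\chi_j$ outside the cone over $\Sigma_y$, which is a $\pi_i$-null set. On the interior of $N_{\zeta_j}$ we have $\chi_j=1$, and only $\pi_j$ and $\pi_{j+1}$ charge the cone over this page. Dominated convergence yields
\begin{align*}
\lim_{t\to0}\int\psi_t\,d\mu\leq\frac{s_n}{|M|}\sum_jc_j|N_{\zeta_j}|.
\end{align*}
Together with the monotonicity and \eqref{eq:large}, this proves the claim.
\end{proof}

\subsection{Proof of the waist inequalities}\label{sec:final}

The last ingredient is the choice of the fiber.

\begin{lma}\label{lem:degree}
Let $f$ be nondegenerate. For every $\eps>0$ there are a regular value $y$ and a function $\varphi\in C^\infty(M)$ such that
\begin{align*}
\|\alpha_y+d\varphi\|_1<2\pi\Fill(\Sigma_y)+\eps,\qquad\Big|\int e^{i\varphi}u_y\,dm\Big|<\eps.
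\end{align*}
\end{lma}

\begin{proof}
We may assume that $\eps$ is small. Let $\mathbb D$ be a closed disc about $0$ of radius greater than $\max|f|$. The function
\begin{align*}
\mathcal F(y)=\inf_\varphi\|\alpha_y+d\varphi\|_1
\end{align*}
is continuous, because $y\mapsto\alpha_y$ is continuous in $L^1$. The inequality $\|\alpha_y+d\varphi\|_1<\mathcal F(y)+\eps$ is an open condition on $y$ and a convex condition on $\varphi$. So a finite partition of unity on $\mathbb D$ produces a continuous family $\varphi_y\in C^\infty(M)$ that satisfies it for every $y\in\mathbb D$. Consider the continuous function
\begin{align*}
b(y)=\int e^{i\varphi_y}u_y\,dm.
\end{align*}

For $y\in\partial\mathbb D$, put $\xi_y=\varphi_y+\arg(1-f/y)$, with the principal branch of the argument. Then
\begin{align*}
\mathcal F(y)=0,\qquad e^{i\varphi_y}u_y=-\frac y{|y|}e^{i\xi_y},\qquad\|d\xi_y\|_1<\eps.
\end{align*}
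Let $\bar\xi_y=\int\xi_y\,dm$. By the $L^1$-Poincar\'e inequality on $M$, for small $\eps$,
\begin{align*}
\Big|b(y)+\frac y{|y|}e^{i\bar\xi_y}\Big|<1\qquad\text{on }\partial\mathbb D.
\end{align*}
Since $\bar\xi_y$ is a continuous real function of $y$, the loop $b|_{\partial\mathbb D}$ has winding number one. Hence $b$ vanishes somewhere in $\mathbb D$. By Sard's theorem there is a regular value $y$ with $|b(y)|<\eps$. By Lemma \ref{lem:fill}, $\mathcal F(y)=2\pi\Fill(\Sigma_y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $W=\sup_y\Fill(\Sigma_y)$. For small $\eps$, take $y$ and $u=e^{i\varphi}u_y$ from Lemma \ref{lem:degree}. Call $\zeta\in S^1$ \emph{good} if it is a regular value of $u$ and
\begin{align*}
|N_\zeta|\leq W+\sqrt\eps.
\end{align*}
Every page has area at least $\Fill(\Sigma_y)$. So \eqref{eq:coarea} shows that the values which are not good form a set of measure at most $\sqrt\eps$. We can therefore cut $S^1$ at finitely many good values into arcs of length at most $6\sqrt\eps$.

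Call $m(u^{-1}(A))$ the \emph{mass} of an arc $A$. If one of our arcs has mass $s$ and midpoint $\zeta$, then
\begin{align*}
\eps>\operatorname{Re}\Big(\bar\zeta\int u\,dm\Big)\geq s\cos(3\sqrt\eps)-(1-s).
\end{align*}
Hence $s\leq\frac12+o(1)$ as $\eps\to0$. List the arcs in cyclic order, and find the first one at which the accumulated mass reaches $\frac12$. Form three groups: the preceding arcs, this arc, and the following arcs. Each group is a possibly empty arc with good endpoints and mass at most $\frac12+o(1)$. Along a sequence $\eps\to0$, the three masses converge to numbers in $[0,\frac12]$ with sum one.

If one of the limits is $\frac12$, we take $k=2$ and use that arc and its complement. The limiting masses are $v^*=(\frac12,\frac12)$. We choose any $q_1\neq q_2$, so that $c_1=c_2$ and $J(v^*)=c_1/\sqrt{2\pi}$.

Otherwise all three limits $v_j^*$ lie in $(0,\frac12)$. We take $k=3$ and let $q$ be a triangle with interior angles $\pi-2\pi v_j^*$. Its normal cones have Gaussian measures $v_j^*$, so $\lambda=0$ is the minimizer in the definition of $J(v^*)$. The three rays then start at the origin, and each has Gaussian length $1/(2\sqrt{2\pi})$.

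In both cases, using \eqref{eq:J} in the second,
\begin{align*}
J(v^*)=\frac1{2\sqrt{2\pi}}\sum_{j=1}^kc_j.
\end{align*}
We apply Proposition \ref{prop:partition} with this fixed $q$, divide by $\sum_jc_j$, and let $\eps\to0$ along the sequence. With a constant $C'$ independent of $t$, we obtain
\begin{align*}
\frac{s_nW}{|M|}\geq\frac1{2\sqrt{2\pi}}\cdot\frac{1-C'e^{-2\Lambda t}}{\sqrt{1-e^{-2t}}}\qquad\text{for all }t>0.
\end{align*}
Letting $t\to\infty$ and using \eqref{eq:sn} gives the inequality of the theorem. If $M$ is not isometric to $S^n$, then $\Lambda>1$ by \eqref{eq:gap}. In that case the last fraction exceeds $1$ for large $t$, and the inequality is strict.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:waist}]
A regular fiber bounds its pages, so it is null-homologous. Theorems \ref{thm:upper} and \ref{thm:lower} give
\begin{align*}
\sup_y|\Sigma_y|\geq\sup_y\Fill(\Sigma_y)\geq\frac{|S^2|}{2|S^3|}\,|M|=\frac{|M|}\pi.
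\end{align*}
The second inequality is strict unless $M$ is isometric to $S^3$.
\end{proof}

\end{document}
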